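\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Blowup and Its Failure for Fractional NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\pt_t u=(-\Delta)^s u-|u|^{2\sigma}u$ on $\R^N$ for $1/2\le s<1$ and powers ranging from $L^2$-critical to energy-critical. For $N\ge2$, we show that radial solutions with negative energy blow up in finite time, except possibly in the two-dimensional energy-critical case. This includes the half-wave equation and removes the restriction $\sigma<2s$. Without symmetry, we prove blowup for decaying data when $\sigma N-2s>4(1-s)^2/(2s-1)$ and $s$ is not too close to $1/2$. Finally, negative energy alone does not force blowup: for a dense set of $s$ and suitable $N$, the $L^2$-critical equation has traveling waves with negative energy.
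\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns singularity formation for the focusing fractional NLS
\begin{equation}\tag{fNLS}\label{fNLS}
i\pt_t u=(-\Delta)^s u-|u|^{2\sigma}u,\qquad u(0)=u_0,\qquad (t,x)\in[0,T)\times\R^N,
\end{equation}
with $s\in[1/2,1)$. The case $s=1/2$ is the half-wave equation. The conserved energy and mass, and the scaling index, are
$$
E[u]=\frac12\|(-\Delta)^{s/2}u\|_{L^2}^2-\frac{1}{2\sigma+2}\|u\|_{L^{2\sigma+2}}^{2\sigma+2},\qquad M[u]=\|u\|_{L^2}^2,\qquad s_c=\frac N2-\frac s\sigma .
$$
We always assume $0\le s_c\le s$. As in \cite{BHL}, a \emph{solution} belongs to $C([0,T);H^{2s}(\R^N))$, and it \emph{blows up in finite time} if necessarily $T<\infty$.

For classical NLS, negative energy forces blowup for data of finite variance \cite{Gl}, and for radial data if $N\ge2$ and $\sigma\le2$ \cite{OT}. Neither decay nor symmetry is needed when $N\ge 2$ and $0<s_c\le1/2$, by the recent works \cite{Ya,LY}. The basic result for $s<1$ is due to Boulenger, Himmelsbach and Lenzmann \cite{BHL}. They proved finite-time blowup of radial solutions for $N\ge2$, $s>1/2$, $s_c>0$ and $\sigma<2s$, and blowup in finite or infinite time for $s_c=0$. Nguyen and Dinh \cite{ND} have since excluded the infinite-time alternative for $s_c=0$, again with $s>1/2$. Cylindrically symmetric data are treated in \cite{GRZ}, and one-dimensional data near the ground state with $s$ close to $1$ in \cite{La}. For the half-wave equation, the known results include minimal mass blowup solutions \cite{KLR,GL}, norm inflation for radial supercritical solutions \cite{BGV}, and Park's theorem \cite{Pa} on blowup for even one-dimensional data with negative energy and nearly minimal mass.

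The statement one would like to have is that \emph{every solution with negative energy blows up in finite time}. We prove it for radial solutions, up to one endpoint, and for decaying solutions away from the $L^2$-critical power. We then show that it is false in general.

\subsection{Radial Blowup in $\R^N$}
Let $Q$ be the ground state of $(-\Delta)^sQ+Q=Q^{2\sigma+1}$ if $s_c<s$, and the Sobolev optimizer solving $(-\Delta)^sQ=Q^{2\sigma+1}$ if $s_c=s$. In the latter case, zeroth powers below are read as $1$.

\begin{theorem}\label{thm:rad}
Let $N\ge2$, $s\in[\frac12,1)$ and $0\le s_c\le s$. Let $u$ be a radial solution of \eqref{fNLS} such that either $E[u_0]<0$, or $E[u_0]\ge0$ and
\begin{align*}
E[u_0]^{s_c}M[u_0]^{s-s_c}&<E[Q]^{s_c}M[Q]^{s-s_c},\\
\|(-\Delta)^{s/2}u_0\|_{L^2}^{s_c}\|u_0\|_{L^2}^{s-s_c}&>\|(-\Delta)^{s/2}Q\|_{L^2}^{s_c}\|Q\|_{L^2}^{s-s_c}.
\end{align*}
\begin{itemize}
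\item[(i)] If $N\ge3$ or $s_c<s$, then $u$ blows up in finite time.
\item[(ii)] If $N=2$ and $s_c=s$, then either $T<\infty$, or $\|(-\Delta)^{s/2}u(t)\|_{L^2}\ge\exp(ct^s)$ for some $c>0$ and all large $t$.
\end{itemize}
\end{theorem}

\begin{remarks*}
1) The cases not covered by \cite{BHL,ND} are the half-wave equation, both $L^2$-critical and supercritical, and the powers $\sigma\ge2s$, which occur only for $N=2$. Local existence for the radial energy-subcritical half-wave equation in $H^1$ is proved in \cite{BGV}.

2) We do not know whether $T=\infty$ can occur in (ii), and we say nothing about $s<1/2$.
\end{remarks*}

\subsection*{Comments on the Proof of Theorem \ref{thm:rad}}
Everything rests on the virial identity of \cite{BHL}. For $\sigma<2s$ we use the vector field $xe^{-|x|^{2s}/\tau}$ introduced in \cite{ND}. For $s_c=0$ and $s>1/2$, Lemma \ref{lem:small} below is a variant of the estimates found there. At fixed $\tau$, these estimates lead to $y'\gtrsim y^{2s}$ for minus the virial, which gives no blowup at $s=1/2$. The new step is to let $\tau$ shrink to zero in finite time.

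For $\sigma\ge2s$ we use a field with slope one on those circles where some dyadic piece of $u$ ever becomes large. Multipliers with slope one on a solution-dependent set also appear in \cite{Ya,LY}, where they move with the mass and rely on the identity between mass current and momentum. That identity fails for $s<1$. Our field is independent of time, and we smooth it separately at each frequency.

\subsection{Blowup without Symmetry, and Its Failure}

\begin{theorem}\label{thm:nonrad}
Let $N\ge1$, $s\in(\frac12,1)$, $s_c\le s$, and put $a=2s/(2s-1)$. Assume $a<N+4s$ and
\begin{equation}\label{gap}
\sigma N-2s>\frac{4(1-s)^2}{2s-1}.
\end{equation}
Then every solution of \eqref{fNLS} with $|x|^{a/2}u_0\in L^2(\R^N)$ and $E[u_0]<0$ blows up in finite time.
\end{theorem}

\begin{theorem}\label{thm:wave}
Let $I\subset(\frac12,1)$ be a nonempty open interval. For infinitely many $N$ there is $\eps_0>0$ with the following property. For each $\eps\in[0,\eps_0]$ there exist $s\in I$, $v\in\R\setminus\{0\}$ and $U\in H^{2s}(\R^N)$ with $|U(x)|\lesssim\jb{x}^{-N-2s}$ such that
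$$
u(t,x)=e^{it}U(x-vte_1)
$$
solves \eqref{fNLS} with $\sigma=2s/N+\eps$, and $E[u]<0$. If $I=(\frac12,1)$, one can take $N=6$.
\end{theorem}

\begin{remarks*}
1) The condition $a<N+4s$ holds in all dimensions if $s\ge0.7$. Theorem \ref{thm:nonrad} covers, for example, the quintic equation on $\R$ and the cubic equations on $\R^2$ and $\R^3$ for all $s>3/4$. As $s\to1$, its hypotheses become those of Glassey's theorem in the supercritical case. We know of no earlier finite-time blowup criterion for \eqref{fNLS} that requires neither symmetry nor closeness to $Q$.

2) Theorem \ref{thm:wave} shows that radial symmetry cannot be dropped from Theorem \ref{thm:rad}. Taking $I\subset(0.7,1)$, it also shows that \eqref{gap} cannot be replaced by $\sigma N>2s$ in Theorem \ref{thm:nonrad}. We do not claim that \eqref{gap} is sharp, and we do not obtain traveling waves for every pair $(N,s)$.

3) All Lebesgue and Sobolev norms of a traveling wave are constant in time. Thus Theorem \ref{thm:wave} contradicts the alternative between blowup and unbounded growth stated for nonradial data in \cite[Corollary 1.4 and Proposition 1.5]{Di}. The classical argument on which that statement is modeled \cite{DWZ} integrates the virial twice by means of the variance law, which is not available for $s<1$.
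\end{remarks*}

\subsection*{Comments on the Proofs of Theorems \ref{thm:nonrad} and \ref{thm:wave}}
For $s<1$, mass can move outward while the momentum points inward. To prove Theorem \ref{thm:nonrad}, we bound this discrepancy by an interpolation argument in the spirit of the Heinz inequality \cite{He}. To prove Theorem \ref{thm:wave}, we exploit it. We glue ground states with different phases into a wave whose momentum $\mathcal P$ stays nonzero as $v\to0$, and we give it a tiny velocity of the opposite sign. At the $L^2$-critical power its energy is $v\mathcal P/(4s)$. The gluing is a Lyapunov--Schmidt reduction, as in \cite{AMPW,DPW}, with $s$ as one of the unknowns.

\subsection*{Notation and Conventions}
We write $D=-i\nabla$, $\jb{x}=(1+|x|^2)^{1/2}$, $\|\cdot\|_r=\|\cdot\|_{L^r}$, $\|\cdot\|=\|\cdot\|_2$, $\langle g,h\rangle=\int\bar g h$ and $(g,h)=\mathrm{Re}\langle g,h\rangle$. We put $q=2\sigma+2$, $f(u)=|u|^{2\sigma}u$, $\delta=\sigma N-2s$, and
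$$
K=\||D|^su\|^2,\qquad P=\|u\|_q^q,\qquad \VV=4sK-\frac{2\sigma N}{\sigma+1}P=4\sigma NE-2\delta K .
$$
In Sections 2 and 3, constants may depend on $u_0$.

\section{Localized Virial Estimates}

\subsection{The Virial Identity}
For a real vector field $X\in W^{1,\infty}$, set
$$
A_X=X\cdot\nabla+\tfrac12\dv X,\qquad \MM_X[u]=2\,\mathrm{Im}\int\bar u\,X\cdot\nabla u .
$$
Since $H^{2s}\subset H^1\cap L^{4\sigma+2}$, solutions belong to $C^1([0,T);L^2)$, and
\begin{equation}\label{vir}
\frac{d}{dt}\MM_X[u]=4(|D|^{2s}u-f(u),A_Xu),\qquad 4(f(u),A_Xu)=\frac{2\sigma}{\sigma+1}\int(\dv X)|u|^q .
\end{equation}
For $m>0$ let $u_m=c_s(-\Delta+m)^{-1}u$, where $c_s^2=\sin(\pi s)/\pi$. We quote the following from \cite[Lemma 2.1 and its proof, Lemma A.2]{BHL}. If $s\in[\frac12,1)$, $u\in H^{2s}$ and $X\in W^{3,\infty}$ is a gradient field, then
\begin{gather}
4(|D|^{2s}u,A_Xu)=\int_0^\infty m^s\int\big\{4\,\overline{\nabla u_m}\cdot(\nabla X)\nabla u_m-(\Delta\dv X)|u_m|^2\big\}\,dx\,dm,\label{bal}\\
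\int_0^\infty m^s\|\nabla u_m\|^2\,dm=s\||D|^su\|^2,\label{plan}\\
\Big|\int_0^\infty m^s\int(\Delta\dv X)|u_m|^2\,dx\,dm\Big|\lesssim\|\Delta\dv X\|_\infty^s\|\dv X\|_\infty^{1-s}\|u\|^2.\label{err}
\end{gather}
In particular, dominated convergence shows that for any solution
\begin{equation}\label{full}
\frac{d}{dt}\MM_{X^n}[u]\to\VV\quad\text{as }n\to\infty,\qquad X^n=(1-n^{-2})\,x\,\jb{x/n}^{-4}.
\end{equation}
The convergence is uniform on compact time intervals, on which the orbit is compact in $H^s$.

\begin{lemma}\label{lem:trap}
Under the hypotheses of Theorem \ref{thm:rad} or \ref{thm:nonrad}, there is $c>0$ such that $K\ge c$ and $cP\le K$ on $[0,T)$. Moreover, $\VV\le-cK$ if $s_c>0$, and $\VV=8sE<0$ if $s_c=0$.
\end{lemma}

\begin{proof}
If $E<0$, the Gagliardo--Nirenberg inequality gives $|E|\le P/q\lesssim K^{\sigma N/2s}$, and $\VV\le-2\delta K$. If $E\ge0$, the sharp form of that inequality and continuity in time give $K_*,\eta>0$ with $K\ge K_*$ and $E\le(1-\eta)(s_c/N)K_*$. This is the computation in \cite[Section 3.1, Case 2]{BHL}, which uses neither $s>1/2$ nor $\sigma<2s$. Since $\delta=2\sigma s_c$, we get $\VV\le-2\delta\eta K$. In both cases $P=(\sigma+1)(K-2E)\lesssim K$.
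\end{proof}

\subsection{An Estimate at All Scales for $\sigma<2s$}
For $\tau>0$, put
$$
\varrho=|x|^{2s}/\tau,\qquad X_\tau=xe^{-\varrho},\qquad \chi=(1-e^{-\varrho})^{1/2},\qquad Y_\tau=\||D|^s(\chi u)\|^2 .
$$
Direct differentiation gives
\begin{equation}\label{weight}
I-\nabla X_\tau\ge\chi^2I,\qquad 0\le N-\dv X_\tau\lesssim\chi^2,\qquad |\Delta\dv X_\tau|+|\nabla\chi|^2\lesssim\tau^{-1}|x|^{2s-2}.
\end{equation}

\begin{lemma}\label{lem:small}
Let $u$ be as in Theorem \ref{thm:rad}, with $\sigma<2s$, and let $b=(N-1)\sigma/(2s-\sigma)\ge1$. There are $c,C>0$ such that, for all $t$ and $\tau$,
\begin{gather}
\pt_t\MM_{X_\tau}[u]\le-c-cY_\tau+C(\tau^{-1}+\tau^{-b}),\label{s1}\\
|\MM_{X_\tau}[u]|+\tau|\pt_\tau\MM_{X_\tau}[u]|\le C\tau Y_\tau.\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1 (Dispersive Term).} By Hardy's inequality and Plancherel's theorem,
\begin{equation}\label{hardy}
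\int_0^\infty m^s\||x|^{s-1}u_m\|^2dm\lesssim\int_0^\infty m^s\||D|^{1-s}u_m\|^2dm=s\|u\|^2 .
\end{equation}
Mollifications of $X_\tau$ obey the last bound in \eqref{weight} uniformly. Hence \eqref{bal} holds for $X_\tau$ by dominated convergence. With $\mathcal W=\int_0^\infty m^s\|\chi\nabla u_m\|^2dm$, we obtain
\begin{equation}\label{s3}
\pt_t\MM_{X_\tau}[u]\le\VV-4\mathcal W+C\tau^{-1}+C\int\chi^2|u|^q .
\end{equation}
Next, the Leibniz rule gives
$$
(\chi u)_m=\chi u_m+(-\Delta+m)^{-1}\big[\dv(u_m\nabla\chi)+\nabla\chi\cdot\nabla u_m\big].
$$
We use $|\xi|/(|\xi|^2+m)\le m^{-s/2}|\xi|^{s-1}$ and the dual Hardy inequality $\||D|^{s-1}(|x|^{s-1}g)\|\lesssim\|g\|$ to find
$$
\|\nabla(\chi u)_m\|\le\|\chi\nabla u_m\|+C\tau^{-1/2}\big(\||x|^{s-1}u_m\|+m^{-s/2}\|\nabla u_m\|\big).
$$
Since $\int_0^\infty\|\nabla u_m\|^2dm=c_s^2\|u\|^2$, it follows from \eqref{plan} and \eqref{hardy} that $Y_\tau\lesssim\mathcal W+\tau^{-1}$.

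\textbf{Step 2 (Nonlinear Term).} Let $\zeta_k$ be the dyadic partition of Lemma \ref{lem:A1}. Put $w_k=\zeta_k\chi u$, and let $\chi_k$ be the value of $\chi$ at $|x|=2^k$. Let $\theta>0$ be small.

If $s_c=0$, then $\sigma/s=2/N$ and $q-\sigma/s\ge2$. Lemma \ref{lem:A1} and the bound $\chi_k^2\le2^{2sk}/\tau$ give
$$
\int\chi^2|u|^q\lesssim\sum_k\chi_k^{-2\sigma}\|w_k\|_q^q\lesssim Y_\tau^{1/N}\sum_k\chi_k^{2-2/N}2^{-k(N-1)\sigma}\|\zeta_ku\|^2\lesssim\tau^{-1+1/N}Y_\tau^{1/N}.
$$
This is at most $\theta Y_\tau+C_\theta\tau^{-1}$. If $s_c>0$, we split the integral at $\varrho=\theta$ and use Lemma \ref{lem:A1}(i):
$$
\int\chi^2|u|^q\le\theta P+C_\theta\tau^{-(N-1)\sigma/2s}K^{\sigma/2s}\le C\theta K+C_\theta'\tau^{-b}.
$$
In both cases, \eqref{s1} follows from \eqref{s3}, Step 1 and Lemma \ref{lem:trap}.

\textbf{Step 3 (Size of the Virial).} Let $Z$ be either $X_\tau/\chi^2$ or $\tau\pt_\tau X_\tau/\chi^2=\varrho X_\tau/\chi^2$. Then $|Z|+|x||\nabla Z|\lesssim\tau|x|^{1-2s}$, and we have to bound $\sum_k\mathrm{Im}\int\bar w_kZ\cdot\nabla w_k$. By scaling, \cite[Lemma A.1]{BHL} says that
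$$
\Big|\int\bar w\,X\cdot\nabla w\Big|\lesssim\big(\|X\|_\infty+r\|\nabla X\|_\infty\big)\big(\||D|^{1/2}w\|^2+r^{-1}\|w\|^2\big)\qquad(r>0).
$$
We take $r=2^k$ and cut off $Z$ to an annulus around the support of $w_k$. Since $2s\ge1$, the $k$-th term is $O(\tau(\||D|^sw_k\|^2+2^{-2sk}\|w_k\|^2))$. Lemma \ref{lem:A1}(ii) now gives \eqref{s2}.
\end{proof}

\subsection{A Frequency-Adapted Estimate for $\sigma\ge2s$}

\begin{lemma}\label{lem:large}
Let $u$ be as in Theorem \ref{thm:rad}, with $N=2$, $\sigma\ge2s$ and $T=\infty$. Put $F(t)=\int_0^tK$. Then $K(t)\gtrsim F(t)^{s+s/\sigma}t^{-s/\sigma}$ for all large $t$.
\end{lemma}

\begin{proof}
Fix a large time $t_1$, and write $F=F(t_1)$ and $\bar K=F/t_1\gtrsim1$. Let $\Lambda\ge1$ be large and $\eps\in(0,1)$ small. Until Step 4, implicit constants do not depend on $t_1,\Lambda,\eps$. For $j\ge0$, set
$$
\lambda_j=2^{-j}\bar K^{-1/2s},\qquad\alpha_j=(\eps2^{sj}\bar K)^{1/2\sigma},\qquad R=\sqrt F/\alpha_0 .
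$$
Since $\sigma\ge1$, we have $R^2\gtrsim t_1$. Take a smooth radial Littlewood--Paley partition $\sum_{j\ge0}S_j^2=1$, where $S_0$ localizes to $|\xi|\le2/\lambda_0$ and $S_j$ to $|\xi|\sim1/\lambda_j$ for $j\ge1$. Write $u^{(j)}=S_ju$ and $\omega_j(x)=\lambda_j^{-2}(1+|x|/\lambda_j)^{-3}$.

\textbf{Step 1 (The Vector Field).} Let $U_j(x)=\sup_{t\le t_1}|u^{(j)}(t,x)|$. The equation gives
$$
\|U_j\|^2\le M+2\int_0^{t_1}\Big(\|u^{(j)}\|\,\||D|^{2s}u^{(j)}\|+\|u^{(j)}\|_q\|S_jf(u)\|_{q'}\Big)dt\lesssim F,
$$
because the integrand is $O(K+\bar K+P)$. Consider the radial maximal function
$$
w_j(x)=\sup_{t\le t_1,\ y\in\R^2}|u^{(j)}(t,y)|\,(1+|x-y|/\lambda_j)^{-3}.
$$
Since $u^{(j)}$ is reproduced by a Schwartz kernel at scale $\lambda_j$, we have $w_j\lesssim\omega_j*U_j$. Hence $\|w_j\|^2\lesssim F$. Define the radial open set and the gradient field
$$
B=\{|x|<R\}\cup\bigcup_{j\ge0}\{w_j>\alpha_j\},\qquad X(x)=g(|x|)\frac{x}{|x|},\qquad g(r)=\int_0^r1_B(r'e_1)\,dr'.
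$$
The eigenvalues of $\nabla X$ are $1_B$ and $g(r)/r\in[0,1]$. By Chebyshev's inequality in polar coordinates,
$$
\|X\|_\infty\le R+\frac1{2\pi R}\sum_j\alpha_j^{-2}\|w_j\|^2\lesssim R .
$$
Let $X_j$ be the convolution of $X$ with a nonnegative radial mollifier supported in the ball of radius $\Lambda\lambda_j$. Put $\MM^\sharp(t)=\sum_j\MM_{X_j}[u^{(j)}(t)]$. Interpolation gives
\begin{equation}\label{l1}
|\MM^\sharp(t)|\lesssim R\sum_j\|u^{(j)}\|\|\nabla u^{(j)}\|\lesssim R\big(\bar K^{1/2s}+K(t)^{1/2s}\big).
\end{equation}

\textbf{Step 2 (Dispersive Term).} We have $0\le\nabla X_j\le I$ and $|\Delta\dv X_j|\lesssim(\Lambda\lambda_j)^{-2}$. Applying \eqref{bal}--\eqref{err} to each $u^{(j)}$ and summing, we get, in the time-integrated sense,
\begin{equation}\label{l2}
\frac{d}{dt}\MM^\sharp\le4sK+C\Lambda^{-2s}(K+\bar K)-4\Big(f(u),\sum_jS_jA_{X_j}S_ju\Big).
\end{equation}

\textbf{Step 3 (Nonlinear Term).} For an affine field $T$, the commutator $[S_j,A_T]$ is a Fourier multiplier. Therefore, with $\Sigma_J=\sum_{j\le J}S_j^2$,
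$$
\sum_{j\le J}S_jA_TS_j=A_T\Sigma_J+\tfrac12[\Sigma_J,A_T].
$$
The last multiplier depends linearly on $\nabla T$, is bounded uniformly in $J$, and is supported where $|\xi|\sim1/\lambda_J$. For almost every $x$, we apply this identity to $T_x(y)=X(x)+\nabla X(x)(y-x)$ and evaluate at $x$. Letting $J\to\infty$ in $L^2$, we find
$$
\sum_jS_jA_{X_j}S_ju=A_Xu+\sum_je_j,\qquad e_j(x)=\big[S_jA_{X_j-T_x}u^{(j)}\big](x).
$$
Let $r=|x-y|+\Lambda\lambda_j$, and let $o(x,r)\le2$ be the essential supremum of $|\nabla X(z)-\nabla X(x)|$ over $|z-x|<r$. Mollification leaves $T_x$ unchanged, so $|X_j-T_x|+r|\nabla(X_j-T_x)|\lesssim r\,o(x,r)$ at the point $y$. Moving the derivative onto the kernel of $S_j$, we obtain
$$
|e_j(x)|\lesssim\Lambda\int\lambda_j^{-2}(1+|x-y|/\lambda_j)^{-10}\,o(x,r)\,|u^{(j)}(y)|\,dy .
$$
There are two cases. Suppose first that the ball $\{|z-x|<r\}$ lies in $B$. There
$$
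\nabla X(z)=I-\big(1-g(|z|)/|z|\big)\big(I-z\otimes z/|z|^2\big).
$$
The right side equals $I$ for $|z|\le R$ and has Lipschitz constant $O(1/R)$ on $\R^2$. Thus $o(x,r)\lesssim r/R$. Otherwise the ball contains a point with $w_j\le\alpha_j$, and then
$$
|u^{(j)}(y)|\lesssim(r/\lambda_j)^3h_j(y),\qquad h_j:=\min(|u^{(j)}|,\alpha_j).
$$
Consequently $|e_j|\lesssim\Lambda^4\omega_j*(h_j+\lambda_jR^{-1}|u^{(j)}|)$. In the same way, $|S_j^2u|\lesssim\omega_j*h_j$ outside $B$. Since
$$
\|h_j\|_q^q\le\alpha_j^{2\sigma}\|u^{(j)}\|^2\lesssim\eps2^{-sj}(K+\bar K),
$$
we conclude that
\begin{equation}\label{l3}
\sum_j\|e_j\|_q+\|u\|_{L^q(\R^2\setminus B)}\lesssim\Lambda^4(\eps^{1/q}+R^{-1})(K+\bar K)^{1/q}.
\end{equation}

\textbf{Step 4 (Conclusion).} Note that $\dv X\ge1_B+1_{\{|x|<R\}}$ and $\|f(u)\|_{q'}\lesssim K^{1-1/q}$. Given $\kappa>0$, we choose first $\Lambda$, then $\eps$, and then take $t_1$ large. By \eqref{vir}, \eqref{l2} and \eqref{l3},
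$$
\frac d{dt}\MM^\sharp\le\VV_R+\kappa(K+\bar K),\qquad\VV_R:=4sK-\frac{2\sigma}{\sigma+1}\Big(P+\int_{|x|<R}|u|^q\Big).
$$
Lemmas \ref{lem:trap} and \ref{lem:A1}(i), and the definition of $E$, give the two bounds
$$
\VV_R\le-cK+CR^{-\sigma}K^{\sigma/2s},\qquad\VV_R\le4\sigma E-2(\sigma-2s)K .
$$
We use the second when $\sigma>2s$ and $(\sigma-2s)K\ge4\sigma|E|$, and the first otherwise. For large $R$, this yields $\VV_R\le-c_1K$ with $c_1>0$ independent of $\kappa$. Take $\kappa=c_1/4$ and integrate over $[0,t_1]$. By \eqref{l1},
$$
F\lesssim\sqrt F\,\bar K^{-1/2\sigma}\big(\bar K^{1/2s}+K(t_1)^{1/2s}\big).
$$
The condition $s_c\le s$ reads $1/s-1/\sigma\le1$. So the first term on the right is $O(\sqrt{F\bar K})=O(F/\sqrt{t_1})$, and it can be absorbed. What remains is the claim.
\end{proof}

\section{Radial Blowup in $\R^N$: Proof of Theorem \ref{thm:rad}}

Suppose that $T=\infty$.

\textbf{Case 1: $\sigma<2s$.} By \eqref{s1}, we can fix $\tau_0$ so large that $\MM_{X_{\tau_0}}[u(t)]\to-\infty$ as $t\to\infty$. For $t_0$ large and $\kappa>0$ small, define
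$$
\tau(t)=\tau_0-\kappa(t-t_0),\qquad y(t)=-\MM_{X_{\tau(t)}}[u(t)],\qquad t_0\le t<t_*:=t_0+\tau_0/\kappa .
$$
With $c,C$ from Lemma \ref{lem:small}, and with $C'$ depending on $\tau_0$ but not on $t_0$, we have
$$
y'\ge(c-C\kappa)Y_\tau-C'\tau^{-b}\ge\frac{c}{2C\tau}|y|-C'\tau^{-b},
$$
provided that $\kappa\le c/(2C)$. Fix $\kappa=c/(2Cb)$. Then $(\tau^by)'\ge-C'$, and so
$$
\tau(t)^by(t)\ge\tau_0^by(t_0)-C'\tau_0/\kappa\ge1
$$
once $t_0$ is large. Hence $y(t)\to\infty$ as $t\uparrow t_*$. This is impossible, because $|y|\le2\|X_\tau\|_\infty\|u\|\|\nabla u\|$ is bounded on $[t_0,t_*)$.

\textbf{Case 2: $\sigma\ge2s$.} For $N\ge3$ we have $\sigma\le2s/(N-2s)<2s$, so here $N=2$. Lemma \ref{lem:large} gives $F'\gtrsim F^{\beta}t^{-s/\sigma}$ for large $t$, where $\beta=s+s/\sigma=1+s-s_c$. If $s_c<s$, then $\beta>1$. Since $s/\sigma<1$, the function $F$ becomes infinite in finite time, a contradiction. If $s_c=s$, then $F'\gtrsim Ft^{s-1}$. Thus $F$, and with it $K=F'$, eventually exceeds $\exp(2ct^s)$ for some $c>0$. \qed

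\section{Blowup without Symmetry: Proof of Theorem \ref{thm:nonrad}}

For $n\ge2$, let $\phi(x)=\jb x/\jb{x/n}$. This weight is bounded and radially increasing. It satisfies $1\le\phi\le\jb x$, $|\nabla\phi|\le1$ and $|\nabla^2\phi|\lesssim1/\phi$, and $\phi\nabla\phi$ is the field $X^n$ of \eqref{full}. Given $\Lambda\ge1$ and $v\in H^{2s}$ with $\|v\|=1$, define
\begin{gather*}
\rho^a=\Lambda^a+\int\phi^a|v|^2,\qquad\mu^s=\|\jb D^sv\|,\\
y=-(v\phi\nabla\phi,Dv),\qquad J=(v\phi^{a-1}\nabla\phi,\jb D^{2s-2}Dv).
\end{gather*}
Thus $y=-\frac12\MM_{X^n}[v]$ measures inward momentum, while $J$ measures outward mass flux.

\begin{lemma}\label{lem:heinz}
If $\mu\ge\Lambda$, then, with constants depending only on $N$ and $s$,
$$
\frac{|J|}{\rho^{a-1}\mu^{2s-1}}+\frac{|y|}{\rho\mu}\le C,\qquad\frac{J}{\rho^{a-1}\mu^{2s-1}}+\frac{y}{\rho\mu}\le\frac{2(1-s)}s+C\Lambda^{-s}.
$$
\end{lemma}

\begin{proof}
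The function
$$
H(z)=\Big\langle(\phi/\rho)^{a\bar z}\,v\nabla\phi,\ (\jb D/\mu)^{2s(1-z)}\jb D^{-1}Dv\Big\rangle
$$
is bounded and continuous on $0\le\mathrm{Re}\,z\le1$, and holomorphic inside. Since $1/a+1/(2s)=1$,
$$
\mathrm{Re}\,H(1/a)=-\frac y{\rho\mu},\qquad\mathrm{Re}\,H(1-1/a)=\frac J{\rho^{a-1}\mu^{2s-1}}.
$$
On the line $z=i\tau$, we move $\jb D^s$ to the left entry. On the line $z=1+i\tau$, we move $\phi^{a/2}$ to the right entry. The Cauchy--Schwarz inequality, Lemma \ref{lem:A2}(i),(ii) and the bound $\|\phi^{a/2-1}v\|\le\rho^{a/2-1}$ give
$$
|H(i\tau)|\le1+C\jb\tau\mu^{-s},\qquad|H(1+i\tau)|\le1+C\jb\tau^C\rho^{-1}.
$$
The Poisson kernel of a strip decays exponentially, so the first assertion follows.

For the second, consider the harmonic function $\mathrm{Re}[H(z)-H(1-\bar z)]$ on $\frac12\le\mathrm{Re}\,z\le1$. It vanishes on the left boundary and is at most $2+C\jb\tau^C\Lambda^{-s}$ on the right boundary. Seen from $z=1-1/a$, the right boundary has harmonic measure $1-2/a=(1-s)/s$.
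\end{proof}

Suppose now that $T=\infty$, and let $\Lambda$ be large. We have $K\ge c$ by Lemma \ref{lem:trap}. After a rescaling $u\mapsto\lambda^{s/\sigma}u(\lambda^{2s}t,\lambda x)$, we may therefore assume $K/M\ge\Lambda^{2s}$ for all times. We take $v=u(t)/\sqrt M$ above, so that $\Lambda^{2s}\le\mu^{2s}\le1+K/M$.

Let $t_1>0$ be arbitrary. Since $E<0$, \eqref{full} allows us to choose $n$ such that
\begin{equation}\label{n1}
y'\ge\delta K/M\ge\delta'\mu^{2s}\quad\text{on }[0,t_1],\qquad\delta'=\delta(1-\Lambda^{-2s}).
\end{equation}
By Lemma \ref{lem:A2}(iii), $\rho'=2s\rho^{1-a}J+O(1)$. Put $\theta=y/(\rho\mu)$. Lemma \ref{lem:heinz} gives
\begin{equation}\label{n2}
|\theta|\le C,\qquad\rho'\le2s\mu^{2s-1}(2\nu-\theta),\qquad\nu=\frac{1-s}s+C\Lambda^{1-2s}.
\end{equation}
By \eqref{gap}, we can fix $\Lambda$ so large that $\gamma:=2s\nu^2/\delta'$ satisfies $2s(1-\gamma)>1$.

In the rest of the proof, constants are independent of $n$ and $t_1$. The decay of $u_0$ bounds $\rho(0)$, and hence $|y(0)|$. By \eqref{n1}, there is a constant $t_0$ with $y\ge1$ on $[t_0,t_1]$. By \eqref{n2}, $\rho(t_0)\le\rho(0)+C\int_0^{t_0}\mu^{2s-1}dt\lesssim1$. On $[t_0,t_1]$ we have
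$$
\frac{\rho'}\rho\le\frac{2s\mu^{2s}}{y}\,\theta(2\nu-\theta)\le\frac{2s\nu^2\mu^{2s}}y\le\gamma\frac{y'}y .
$$
Thus $\rho\lesssim y^\gamma$, and $y'\gtrsim\mu^{2s}\gtrsim(y/\rho)^{2s}\gtrsim y^{2s(1-\gamma)}$. This superlinear inequality bounds $t_1$ by a constant, although $t_1$ was arbitrary. \qed

\section{Traveling Waves with Negative Energy: Proof of Theorem \ref{thm:wave}}

Write $p=N+2s$. We have to solve
\begin{equation}\label{tw}
\mathcal R(U):=(|D|^{2s}+1-vD_1)U-f(U)=0 .
\end{equation}

\subsection{The Configuration}
Let $6\le n\le N$, and split $\R^N=\R e_1\times\R^{n-1}\times\R^{N-n}$. Let $B$ be the set of the $k=\binom n2$ edge midpoints of a regular simplex centered at the origin of $\R^{n-1}$, scaled to lie on the unit sphere. Each point of $B$ has $2(n-2)$ others at squared distance $n/(n-2)$, and the remaining $\binom{n-2}2$ at squared distance $2n/(n-2)$.

For $b,h>0$ and $\theta\in(0,\pi)$, consider the following $k+3$ points $\xi_j$ with phases $\theta_j$:
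\begin{itemize}
\item the origin, with phase $0$;
\item the points of $bB$, with phase $\pi$;
\item the points $\pm he_1$, with phases $\pm\theta$.
\end{itemize}
With $c=\cos\theta$, their interaction energy is
\begin{align*}
\mathcal S&=\sum_{i<j}\frac{\cos(\theta_i-\theta_j)}{|\xi_i-\xi_j|^p}=\beta(p)b^{-p}+2c\big[h^{-p}-k(b^2+h^2)^{-p/2}\big]+(2c^2-1)(2h)^{-p},\\
\beta(p)&=k\Big[(n-2)\Big(\frac{n-2}n\Big)^{p/2}+\frac12\binom{n-2}2\Big(\frac{n-2}{2n}\Big)^{p/2}-1\Big].
\end{align*}
We set $b=1$ after differentiating. In place of $h$ we use the variable $w=k\kappa^{p/2}$, where $\kappa=h^2/(1+h^2)$. The gradient of $\mathcal S$ in $(b,h,\theta)$ is equivalent to the three functions
\begin{align*}
\Phi_1&=-\frac{h^p}{2\sin\theta}\,\pt_\theta\mathcal S=1-w+2^{1-p}c,\\
\Phi_2&=\frac{h^{p+1}}p\,\pt_h\mathcal S=-2c(1-w\kappa)+(1-2c^2)2^{-p},\\
\Phi_3&=-\frac1p(\pt_b+h\pt_h)\mathcal S=\beta(p)+h^{-p}\big[2c(1-w)+(2c^2-1)2^{-p}\big].
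\end{align*}

\begin{lemma}\label{lem:box}
For infinitely many $N$, and for $N=6$ if $I=(\frac12,1)$, there are $n$, $\eta>0$ and $[p_1,p_2]\subset N+2I$ with the following properties. On the box
$$
\mathcal B=\{|w-1|\le\eta,\ |c|\le\tfrac1{10},\ p_1\le p\le p_2\}
$$
we have $1-w\kappa\ge\eta\ge10\cdot2^{-p}$. Moreover, $\Phi_1,\Phi_2,\Phi_3$ have strictly opposite signs on the two faces of $\mathcal B$ belonging to $w,c,p$, respectively.
\end{lemma}

\begin{proof}
The displayed inequalities imply the claims about $\Phi_1$ and $\Phi_2$, and also $|\Phi_3-\beta|\le\eta h^{-p}$. So it suffices to arrange these inequalities together with $\beta(p_1)>\eta h^{-p}$ and $\beta(p_2)<-\eta h^{-p}$ on $\mathcal B$. Note that $\kappa=(w/k)^{2/p}$ and $h^{-2}=\kappa^{-1}-1$.

For $n=N=6$, take $\eta=1/10$. If $7\le p\le8$, then $0.44<\kappa<0.53$ and $h^{-p}<3$. Here $\beta(p)=60(2/3)^{p/2}+45\cdot3^{-p/2}-15$, so $\beta(7)>0.4$ and $\beta(8)<-2$. We choose $p_1$ close to $7$ and $p_2$ close to $8$.

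For large $n$, take $\eta=1/n$ and put
$$
p_*(n)=\frac{2\log(n-2)}{\log(n/(n-2))}=(n-1)\log(n-2)+o(1).
$$
Uniformly for $|p-p_*|\le1$, we have $\kappa=1-(4+o(1))/n$, $h^{-p}\le1$ and $\beta(p)=(k/n)(p_*-p+o(1))$. Hence $p_{1,2}=p_*\mp d$ will do, for any fixed $d\in(0,1)$.

Finally, the increments of $p_*(n)$ are $\log n+1+o(1)$. Modulo $1$, they therefore stay in any prescribed small interval for arbitrarily long runs of $n$. It follows that $p_*(n)$ modulo $1$ visits every interval infinitely often. For small $d$, infinitely many $n$ thus admit an integer $N$ with $[p_1,p_2]\subset N+2I$, and $N\ge n$ when $n$ is large.
\end{proof}

We fix these data and let $\sigma=2s/N+\eps$ with $0\le\eps\le\eps_1$, where $\eps_1$ is so small that $s_c<s$ and $2\sigma<1$. Then $f'$ is H\"older continuous of order $2\sigma$, and $2\sigma p>4s>2$. All estimates below are uniform in $(w,c,p)\in\mathcal B$ and in $\eps$.

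\subsection{Lyapunov--Schmidt Reduction}
Let $\ell$ be large, and put $v=-\ell^{-N-4}$ and $z_j=\ell\xi_j$. For any function $Z$, write $Z_j=e^{i\theta_j}Z(\cdot-z_j)$. Let $G$ be the kernel of $(|D|^{2s}+1)^{-1}$, and set
$$
W=\sum_jQ_j,\qquad\LL=|D|^{2s}+1-f'(Q),\qquad\LL_W=|D|^{2s}+1-f'(W).
$$
These operators are real-linear and self-adjoint for $(\cdot,\cdot)$. By Appendix B, $\ker\LL$ is spanned by $iQ,\pt_1Q,\dots,\pt_NQ$. Let $\ZZ$ be the real span of all $Z_j$ with $Z\in\ker\LL$. For $U=W+\psi$ we have
\begin{gather*}
\mathcal R(U)=\LL_W\psi-\mathcal E-\mathcal N(\psi)-vD_1U,\\
\mathcal E=f(W)-\sum_jf(Q_j),\qquad\mathcal N(\psi)=f(W+\psi)-f(W)-f'(W)\psi .
\end{gather*}

\textbf{Step 1 (Linear Theory).} For large $\ell$ and $g\in L^2\cap L^\infty$, there is a unique $\psi\in H^{2s}$ with $\psi\perp\ZZ$ and $\zeta:=\LL_W\psi-g\in\ZZ$. It satisfies
\begin{equation}\label{lin}
\|\psi\|_r+\|\nabla\psi\|_r\lesssim\|g\|_r\qquad(r=2,\infty).
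\end{equation}
To see this, write $\psi=G*(f'(W)\psi+g+\zeta)$. Since $G\in W^{1,1}$, bootstrapping shows that an $L^2$ solution is bounded. As $\ell\to\infty$, we have $\LL_WZ_j\to0$ in $L^1\cap L^2$ for $Z\in\ker\LL$. Testing against these functions gives $\|\zeta\|_r\lesssim\|g\|_r+o(1)\|\psi\|_r$, and hence $\|\nabla\psi\|_r\lesssim\|\psi\|_r+\|g\|_r$.

If \eqref{lin} failed, there would be a sequence with $\ell\to\infty$, convergent parameters, $\|\psi\|_r=1$ and $\|g\|_r\to0$. Along a subsequence, each $e^{-i\theta_j}\psi(\cdot+z_j)$ converges in $L^r_{\rm loc}$ to a solution of $\psi_*=G*(f'(Q)\psi_*)$ in $L^r$. This limit lies in $\ker\LL$, where for $r=\infty$ we use Lemma \ref{lem:B}(ii). It is also orthogonal to $\ker\LL$, so it vanishes. Then $f'(W)\psi\to0$ and hence $\psi\to0$ in $L^r$, a contradiction. Existence follows from the case $r=2$ by self-adjointness.

\textbf{Step 2 (Fixed Point).} Let $\Omega_j$ be the set of points to which $z_j$ is the nearest center. On $\Omega_j$ we have $|W-Q_j|+|\mathcal E|\lesssim(\ell+|x-z_j|)^{-p}$. Thus $\|\mathcal E\|_*\lesssim\ell^{-p}$ in the norm $\|g\|_*=\|g\|_\infty+\ell^{-N/2}\|g\|$. Also,
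$$
\|\mathcal N(\psi)-\mathcal N(\tilde\psi)\|_*\lesssim(\|\psi\|_\infty+\|\tilde\psi\|_\infty)^{2\sigma}\|\psi-\tilde\psi\|_* .
$$
By \eqref{lin} and the contraction principle, there is a unique small $\psi\perp\ZZ$ with $\mathcal R(W+\psi)\in\ZZ$, and
\begin{equation}\label{psi}
\|\psi\|_*+\|\nabla\psi\|_*\lesssim\ell^{-p}.
\end{equation}
The integral form of the problem depends continuously on the parameters by Lemma \ref{lem:B}, and so does $\psi$.

By uniqueness, $U=W+\psi$ and $\mathcal R(U)$ share the symmetries of $W$. These are the permutations of the simplex, the map $-1$ on $\R^{N-n}$, and the map $U\mapsto\overline{U(-x_1,x')}$. Each of them commutes with $D_1$. The last one reverses $iQ$ and $\pt_1Q$ at the centers in the plane $x_1=0$. The stabilizer of a point of $B$ fixes, within that plane, only the line through that point. Hence the invariant elements of $\ZZ$ are spanned by $\pt_bW$, $\pt_hW$ and $\pt_\theta W$. So \eqref{tw} holds as soon as $\mathcal R(U)$ is orthogonal to these three functions.

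\textbf{Step 3 (Expansion).} For $Z\in H^{2s}$ with $|Z|\lesssim\jb x^{-p}$, we claim that
\begin{equation}\label{test}
(Z_j,\mathcal R(U))=((\LL Z)_j,\psi)-\sum_{i\ne j}((f'(Q)Z)_j,Q_i)+O(\ell^{-p-2s}).
\end{equation}
Indeed, the error is the pairing of $Z_j$ with
$$
(f'(Q_j)-f'(W))\psi-\mathcal N(\psi)-vD_1U-\mathcal E+f'(Q_j)(W-Q_j).
$$
On $\Omega_j$, this expression is $O(\ell^{-p-2})$, by \eqref{psi} and $2\sigma p>2$. Outside $\Omega_j$, the first four terms are $O(\ell^{-p})$, and $Z_j$ has $L^1$ norm $O(\ell^{-2s})$ there. The last term contributes $O(\ell^{-p-2}\|W-Q_j\|_1)$ outside $\Omega_j$. This proves \eqref{test}.

We have $(f(Q_j),Q_i)=\cos(\theta_i-\theta_j)\,(f(Q)*Q)(z_i-z_j)$. By Lemma \ref{lem:B}(iii), $f(Q)*Q$ and its gradient are asymptotic to $\alpha|x|^{-p}$ and its gradient, with $\alpha>0$. Apply \eqref{test} with $Z\in\ker\LL$. Differentiation in $b$ or $h$ costs a factor $\ell$, and $2s>1$. Therefore
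$$
(\pt_\mu W,\mathcal R(U))=-\alpha\ell^{-p}\big(\pt_\mu\mathcal S+o(1)\big),\qquad\mu\in\{b,h,\theta\}.
$$
For large $\ell$, the three remaining equations thus take the form $\Phi_i+o(1)=0$, with continuous left sides. By Lemma \ref{lem:box} and the Poincar\'e--Miranda theorem, they have a solution in $\mathcal B$, for each $\eps$. We have found $s\in I$ and a solution $U\in H^{2s}$ of \eqref{tw}. Since $U=G*f(U)+v(D_1G)*U$, Lemma \ref{lem:B}(ii) gives $|U|\lesssim\jb x^{-p}$.

\subsection{Momentum and Energy}
Let $\mathcal P=(U,D_1U)$. By \eqref{psi},
$$
\mathcal P=(D_1W,W)+2(D_1W,\psi)+O(\ell^{-p-2s}).
$$
Let $R$ be the function from Lemma \ref{lem:B}(iv), so that $\LL(iR)=D_1Q$. We compute $(D_1W,\psi)$ from \eqref{test} with $Z=iR$ and $\mathcal R(U)=0$. For real $g$ we have $((ig)_j,Q_i)=\sin(\theta_i-\theta_j)(g*Q)(z_i-z_j)$. Hence
$$
\mathcal P=\sum_{i\ne j}\sin(\theta_i-\theta_j)\big[(2Q^{2\sigma}R-\pt_1Q)*Q\big](z_i-z_j)+O(\ell^{-p-2s}),
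$$
where the sum runs over ordered pairs. Differentiating explicitly, we find
$$
\sum_{i\ne j}\sin(\theta_i-\theta_j)\,(\pt_1|\cdot|^{-p})(\xi_i-\xi_j)=-4p\sin\theta\;h^{-p-1}\big(1-w\kappa+2^{-p-1}c\big).
$$
By Lemma \ref{lem:box}, this is negative and bounded away from zero on $\mathcal B$. Lemma \ref{lem:B}(iv) now yields $\mathcal P\gtrsim\ell^{-p-1}\ge\ell^{-N-3}$.

Finally, we apply \eqref{full} to $u=e^{it}U(x-vte_1)$ at $t=0$. The left side equals $2v(U\pt_1X^n,DU)$, which tends to $2v\mathcal P$. Thus $\VV=2v\mathcal P$. Since $\delta=N\eps$ and $K\lesssim1$,
$$
4\sigma NE[U]=2v\mathcal P+2N\eps K\le-c\,\ell^{-2N-7}+C\eps .
$$
We fix $\ell$ large and take $\eps_0=\ell^{-2N-8}$. Then $E[U]<0$ for all $\eps\in[0,\eps_0]$. \qed

\appendix

\section{Various Estimates}

Let $\zeta_k=\zeta(2^{-k}\cdot)$, $k\in\mathbb Z$, be smooth and radial, supported in $2^{k-1}\le|x|\le2^{k+1}$, with $\sum_k\zeta_k^2=1$ for $x\ne0$.

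\begin{lemma}\label{lem:A1}
Let $N\ge2$, $s\in[\frac12,1)$ and $w\in H^s(\R^N)$.
\begin{itemize}
\item[(i)] If $w$ is radial, then $\int_{|x|\ge R}|w|^q\lesssim R^{-(N-1)\sigma}\|w\|^{q-\sigma/s}\||D|^sw\|^{\sigma/s}$.
\item[(ii)] $\sum_k\big(\||D|^s(\zeta_kw)\|^2+2^{-2sk}\|\zeta_kw\|^2\big)\lesssim\||D|^sw\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g$ be the dyadic piece of $w$ at frequency $2^j$. Strauss' inequality $|x|^{N-1}|g(x)|^2\lesssim\|g\|\|\nabla g\|$ gives
$$
\|g\|_{L^q(|x|\ge R)}\lesssim(2^jR^{1-N})^{\sigma/q}\min\big(\|w\|,2^{-sj}\||D|^sw\|\big).
$$
Since $0<\sigma/q<s$, we can sum over $j\in\mathbb Z$.

(ii) Write $\||D|^s\cdot\|^2$ as a Gagliardo double integral, and use
$$
\sum_k|\zeta_k(x)-\zeta_k(y)|^2\lesssim\min(1,|x-y|^2/|x|^2).
$$
This bounds the left side by $C\||D|^sw\|^2+C\||x|^{-s}w\|^2$. Hardy's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:A2}
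Let $a<N+4s$ and $\phi$ be as in Section 4. Uniformly in $n\ge2$ and $\tau\in\R$, we have for $v\in H^{2s}$:
\begin{itemize}
\item[(i)] $\|[\jb D^s,\phi^{ia\tau}\nabla\phi]v\|\lesssim\jb\tau\|v\|$;
\item[(ii)] $\|[\phi^{a/2},\jb D^{2is\tau-1}D]v\|\lesssim\jb\tau^C\|\phi^{a/2-1}v\|$;
\item[(iii)] $\langle v,i[|D|^{2s},\phi^a]v\rangle=2sa\,(v\phi^{a-1}\nabla\phi,\jb D^{2s-2}Dv)+O(\|\phi^{a/2}v\|\|\phi^{a/2-1}v\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $z=x-y$, and note that $\phi(x)\le(1+|z|)\phi(y)$. The multipliers $\jb D^s$, $\jb D^{2is\tau-1}D$ and $\jb D^{2s}$ have smooth symbols of orders $d=s,0,2s$. Off the origin, their kernels are $O(|z|^{-N-d}\jb z^{-L})$ for every $L$, with constants polynomial in $\tau$. Now (i) and (ii) follow from the mean value theorem and Young's inequality.

For (iii) with $\jb D^{2s}$ in place of $|D|^{2s}$, expand $\phi^a(y)$ around $x$. The linear term gives the main term. The remainder is $O(|z|^2\jb z^C\phi(x)^{a/2}\phi(y)^{a/2-1})$, which suffices since $2s<2$.

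It remains to treat
$$
|D|^{2s}-\jb D^{2s}=\frac s{\Gamma(1-s)}\int_0^\infty(e^{-t}-1)\,e^{t\Delta}\,t^{-1-s}dt .
$$
Its kernel $k_0$ is integrable and $O(|z|^{-N-2s})$. By symmetry, assume $|x|\ge|y|$. Then $|\phi^a(x)-\phi^a(y)|\le a|z|\phi(x)^{a-1}$ and $\phi(x)/\phi(y)\le\jb x/\jb y$. So we need the kernel
$$
1_{\{|x|\ge|y|\}}\,|z||k_0(z)|\,(\jb x/\jb y)^{a/2-1}
$$
to be bounded on $L^2$. For $|x|\le2\jb y$, it is dominated by $C|z||k_0(z)|$, which is integrable since $2s>1$. For $|x|>2\jb y$, it is $O(\jb x^{a/2-N-2s}\jb y^{1-a/2})$. This is square integrable on that region, because $a<N+4s$ and $s>1/2$.
\end{proof}

\section{Ground States and Their Tails}

We use the following results of Frank, Lenzmann and Silvestre \cite{FLS}. For $s_c<s$, the equation $(|D|^{2s}+1)Q=Q^{2\sigma+1}$ has, up to translations, exactly one nonnegative nontrivial solution in $H^s$ of Morse index one. It is bounded, positive, radial and decreasing. The kernel of $|D|^{2s}+1-(2\sigma+1)Q^{2\sigma}$ is spanned by the $\pt_jQ$. By the Perron--Frobenius theorem, the kernel of $L_-=|D|^{2s}+1-Q^{2\sigma}$ is spanned by $Q$.

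We say that $F$ has \emph{tail} $\alpha$ if $\nabla^j(F-\alpha|x|^{-p})=o(|x|^{-p-j})$ as $|x|\to\infty$ for $j=0,1$.

\begin{lemma}\label{lem:B}
The following hold uniformly for $(s,\sigma)$ in the compact set used in Section 5.
\begin{itemize}
\item[(i)] $G$ is positive, radial and decreasing, has a positive tail, and depends continuously on $s$ in $W^{1,1}$.
\item[(ii)] There is $\eps_*>0$ with the following property. Let $\psi$ and $V\ge0$ be bounded, with $V\le\eps_*$ outside a ball. If $|\psi|\le(G+|\nabla G|)*(V|\psi|)+C\jb x^{-p}$, then $|\psi|\lesssim\jb x^{-p}$.
\item[(iii)] $Q$ depends continuously on $(s,\sigma)$ in $H^1\cap W^{1,\infty}$. Both $Q$ and $f(Q)*Q$ have positive tails.
\item[(iv)] There is a real $R\in H^{2s}$ with $L_-R=-\pt_1Q$ and $|R|\lesssim\jb x^{-p}$ such that, for some $\gamma\gtrsim1$,
$$
(2Q^{2\sigma}R-\pt_1Q)*Q=-\gamma\,\pt_1|x|^{-p}+o(|x|^{-p-1}).
$$
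\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $Y$ be the kernel of $(1-\Delta)^{-1}$. The Stieltjes representation of $(1+\lambda^s)^{-1}$ gives
$$
G(x)=c_s^2\int_0^\infty\frac{m^s}{|1+e^{i\pi s}m^s|^2}\,m^{N/2-1}Y(\sqrt m\,x)\,dm .
$$
The integral converges in $W^{1,1}$ because $s>1/2$. The tail is obtained by substituting $m=t/|x|^2$ and using dominated convergence.

(ii) With $H=G+|\nabla G|$, we have $H*\jb\cdot^{-p}\le C_0\jb x^{-p}$ and $|\psi|\le\eps_*H*|\psi|+C'\jb x^{-p}$. Iterate this inequality, with $\eps_*\max(C_0,\|H\|_1)<1$.

(iii) Apply the implicit function theorem to $Q=G*Q_+^{2\sigma+1}$ on the real radial functions in $L^2\cap L^\infty$. The derivative is the identity minus a compact operator, and it is injective by nondegeneracy. The nearby solutions are positive. They have Morse index one, since the $N$-dimensional kernel persists by translation invariance. Hence they are the ground states. Continuity of $\nabla Q$ follows from (i), and $Q\lesssim\jb x^{-p}$ follows from (ii).

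Now let $F\in W^{1,1}$ have tail $\alpha$, and let $|g|\lesssim\jb x^{-p-2}$. Then $F*g$ has tail $\alpha\int g$. If $g$ is odd, then moreover
\begin{equation}\label{odd}
F*g=-\alpha\Big(\int yg(y)\,dy\Big)\cdot\nabla|x|^{-p}+o(|x|^{-p-1}).
\end{equation}
Both facts follow from dominated convergence on $|y|\le|x|/2$, since the rest of the convolution is $O(|x|^{-p-2})$. As $f(Q)\lesssim\jb x^{-p-2}$, the first fact applies to $Q=G*f(Q)$ and then to $Q*f(Q)$.

(iv) The operator $\mathcal Kg=Q^\sigma\,G*(Q^\sigma g)$ is compact, nonnegative and positivity improving on $L^2$, and it fixes $Q^{\sigma+1}$. So its norm is less than $1$ on functions odd in $x_1$. We can therefore solve $R=G*(Q^{2\sigma}R-\pt_1Q)$ by a Neumann series for $Q^\sigma R$. The solution is odd in $x_1$ and even in the other variables. It is bounded by bootstrapping, and it decays by (ii).

Since $G$ is radially decreasing, convolution with $G$ preserves the cone of functions that are odd in $x_1$ and nonnegative for $x_1>0$. This cone contains $-\pt_1Q$, so $x_1R\ge0$. Let $\alpha$ be the tail of $Q$. By \eqref{odd},
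$$
(Q^{2\sigma}R)*Q=-\alpha\Big(\int y_1Q^{2\sigma}R\Big)\pt_1|x|^{-p}+o(|x|^{-p-1}).
$$
To evaluate $\pt_1Q*Q$ at a distant point $x$, split $Q=Q^\flat+Q^\sharp$ smoothly, with $Q^\flat$ supported in $|y|\le|x|/3$ and $Q^\sharp$ in $|y|\ge|x|/4$. Then
$$
(\pt_1Q*Q)(x)=2(Q^\flat*\pt_1Q)(x)+(Q^\sharp*\pt_1Q^\sharp)(x)=2\alpha\Big(\int Q\Big)\pt_1|x|^{-p}+o(|x|^{-p-1}).
$$
The claim follows with $\gamma=2\alpha\int(Q+y_1Q^{2\sigma}R)\,dy\ge2\alpha\int Q$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMPW} W. Ao, M. Musso, F. Pacard and J. Wei, \emph{Solutions without any symmetry for semilinear elliptic problems}, J. Funct. Anal. 270 (2016).
\bibitem{BGV} J. Bellazzini, V. Georgiev and N. Visciglia, \emph{Long time dynamics for semirelativistic NLS and half wave in arbitrary dimension}, arXiv:1611.04823.
\bibitem{BHL} T. Boulenger, D. Himmelsbach and E. Lenzmann, \emph{Blowup for fractional NLS}, J. Funct. Anal. 271 (2016), 2569--2603.
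\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Concentrating standing waves for the fractional nonlinear Schr\"odinger equation}, J. Differential Equations 256 (2014).
\bibitem{Di} V. D. Dinh, \emph{Blow-up criteria for fractional nonlinear Schr\"odinger equations}, arXiv:1808.07368.
\bibitem{DWZ} D. Du, Y. Wu and K. Zhang, \emph{On blow-up criterion for the nonlinear Schr\"odinger equation}, arXiv:1309.6782.
\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{GL} V. Georgiev and Y. Li, \emph{Blowup dynamics for mass critical half-wave equation in 2D}, arXiv:2211.09494.
\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).
\bibitem{GRZ} T. Gou, V. D. R\u adulescu and Z. Zhang, \emph{Blow-up of cylindrically symmetric solutions for fractional NLS}, arXiv:2406.03842.
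\bibitem{He} E. Heinz, \emph{Beitr\"age zur St\"orungstheorie der Spektralzerlegung}, Math. Ann. 123 (1951).
\bibitem{KLR} J. Krieger, E. Lenzmann and P. Rapha\"el, \emph{Nondispersive solutions to the $L^2$-critical half-wave equation}, Arch. Ration. Mech. Anal. 209 (2013).
\bibitem{La} Y. Lan, \emph{Blow-up dynamics for $L^2$-critical fractional Schr\"odinger equations}, Int. Math. Res. Not. (2022).
\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.
\bibitem{ND} N. U. C. Nguyen and V. D. Dinh, \emph{Finite-time blow-up for the radial mass-critical fractional nonlinear Schr\"odinger equation}, arXiv:2611.22003.
\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991).
\bibitem{Pa} J. Park, \emph{Finite-time blow-up for the mass-critical half-wave equation with negative energy}, arXiv:2607.28194.
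\bibitem{Ya} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.
\end{thebibliography}

\end{document}
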